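\documentclass[a4paper,12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\setlist{noitemsep}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
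\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eHK}{e_{\mathrm{HK}}}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{Limit Hilbert--Kunz multiplicities and $F$-signatures\\ for classical invariant rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Hilbert--Kunz multiplicities and $F$-signatures converge to rational
numbers as the characteristic tends to infinity, for generic, symmetric and
skew-symmetric determinantal rings of every size and rank, and for the homogeneous
coordinate rings of all Grassmannians. The same holds for cones over arbitrary flag
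varieties, and for all normal affine horospherical varieties. For each of these
singularities, a single module in characteristic zero computes the limit $F$-signature
and the limit Hilbert--Kunz multiplicity of every ideal of finite colength. The module
is constructed from the noncommutative Springer resolution.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

\begin{para}\label{p-list}
Let $R$ be the coordinate ring of a complex affine variety of dimension $d\geq 1$,
with a maximal ideal $\fm$. We have in mind the following rings, with their
homogeneous maximal ideals:
\begin{itemize}
\item The ring of functions on $m\times n$ matrices of rank at most $r$;
\item The ring of functions on symmetric $n\times n$ matrices of rank at most $r$;
\item The ring of functions on skew-symmetric $n\times n$ matrices of rank at most $r$;
\item The Pl\"ucker coordinate ring of the Grassmannian $\mathrm{Gr}(r,n)$;
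\item The section ring of an ample line bundle on a flag variety $G/P$.
\end{itemize}
The first four are the classical rings of invariants of the general linear,
orthogonal, symplectic and special linear groups.

Reducing $R$ to a field $k$ of characteristic $p$ gives a ring $R_k$, which has an
\emph{$F$-signature} $s(R_k)$, and a \emph{Hilbert--Kunz multiplicity} $\eHK(I_k)$ for
each $\fm$-primary ideal $I$. These numbers usually vary with $p$. For every ring in
the list, we construct a finitely generated $R$-module $M$ such that
\begin{equation}\label{eq-main}
\lim_{p\to\infty}\eHK(I_k)=\frac{\ell(M/IM)}{\rk M}\ ,
\qquad
\lim_{p\to\infty}s(R_k)=\frac{\frk M}{\rk M}
\end{equation}
for all $I$, where $\ell$ is the length and $\frk M$ is the largest rank of a free
summand of $M_\fm$. In particular, the limits exist and are rational.
\end{para}

\begin{para}
Here are two special cases.

For the quadric cone in five variables, which is the cone over a flag variety of
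$\mathrm{Sp}_4$, the Hilbert--Kunz multiplicity of the maximal ideal is
$(29p^2+15)/(24p^2+12)$ for odd $p$; see \cite{WY}. Thus the limit in \eqref{eq-main}
cannot be omitted.

For the generic determinant, that is, for $\FF_p[x_{ij}]/(\det)$ with $1\leq i,j\leq n$,
we know of no such formula when $n\geq 3$. Our results show that
\[
\dim_{\FF_p}\FF_p[x_{ij}]\big/\bigl(\det,\ x_{ij}^p\bigr)
\]
agrees with a polynomial in $p$ for all large $p$, that the Hilbert--Kunz multiplicity
tends to the leading coefficient of this polynomial, and that the $F$-signature also
tends to a rational number.
\end{para}

\begin{para}
The Hilbert--Kunz multiplicity was introduced by Monsky \cite{Mon}. The $F$-signature
originates in work of Smith and Van den Bergh \cite{SV} and of Huneke and Leuschke
\cite{HL}, and Tucker \cite{Tuc} proved that it always exists. To obtain invariants of
complex singularities from them, one needs to know that they converge as $p\to\infty$.
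This is a long-standing open problem; see Brenner, Li and Miller \cite{BLM} and
Smirnov \cite{Smi} for discussions.

Convergence is known when the numbers do not depend on $p$, as for toric rings
\cite{Bru,Sin} and finite quotient singularities. Trivedi \cite{Tri} proved it for
Hilbert--Kunz multiplicities of graded rings of dimension two. Diagonal hypersurfaces
were treated by Gessel and Monsky \cite{GM}, and by Caminata, Shideler, Tucker and
Zerman \cite{CSTZ}. For quotients by reductive groups, Takagi and Yamaguchi \cite{TY}
showed that the $F$-signatures stay bounded away from zero, which does not decide
whether they converge.

Among the rings in \S\ref{p-list}, these results cover the matrices of rank one, which
are toric, and the quadrics. In addition, Fakhruddin and Trivedi \cite{FT} computed
the Hilbert--Kunz multiplicity of anticanonically embedded complete flag varieties,
and Raedschelders, \v{S}penko and Van den Bergh \cite{RSV} determined the Frobenius
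summands for $\mathrm{Gr}(2,n)$. We are not aware of an earlier proof that either limit
exists for the $3\times3$ determinant or for $\mathrm{Gr}(3,6)$. The methods used for
tori and finite groups rely on linear reductivity, which the classical groups lack in
positive characteristic; their invariant rings are rarely even direct summands of the
polynomial ring \cite{HJPS}.
\end{para}

\begin{para}
Our main tool is the localization theory of Bezrukavnikov, Mirkovi\'c and Rumynin
\cite{BMR}, in which differential operators on a flag variety become the endomorphisms
of a vector bundle near the zero section of the cotangent bundle. Bezrukavnikov and
Mirkovi\'c \cite{BM} proved that the summands of this bundle come from characteristic
zero. This deep theorem, a geometric counterpart of the results of Andersen, Jantzen
and Soergel \cite{AJS}, is the source of all independence of $p$ in this paper. The
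link between localization and Frobenius pushforwards on flag varieties is well known;
see \cite{HKR,Sam}.

For determinantal rings we use a second known fact: they are highest weight modules
for a larger Lie algebra, in which the matrix entries span an abelian nilradical. See
Howe \cite{How}, Levasseur and Stafford \cite{LS}, and Joseph \cite{Jos}. Reductions
of highest weight modules modulo $p$ have been studied by Bezrukavnikov and Losev
\cite{BL}. In our situation, the Frobenius pushforward of the ring is this module
regarded over the $p$-centre. We show that it can be recovered from a generalized
Verma module by taking the head at one generic point. That operation is Morita
invariant and makes sense in characteristic zero, so it determines the pushforward up
to isomorphism, uniformly in $p$.
\end{para}

\subsection{Main results}

\begin{para}\label{p-uniform}
Let $(R,\fm)$ be as in \S\ref{p-list}, with $R$ defined over $\QQ$, and let hats denote
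completion at $\fm$. A \emph{uniform decomposition} of $(R,\fm)$ consists of finitely
many finitely generated $R$-modules $M_i$, and non-negative integers $n_i(p)$ with
\[
n_i(p)=c_i\,p^d+O(p^{d-1})\ ,\qquad c_i\in\QQ\ ,
\]
such that for all reductions, in the sense explained below,
\begin{equation}\label{eq-uniform}
F_*\widehat R_k\simeq\bigoplus_i \widehat M_{i,k}^{\,\oplus n_i(p)}\ .
\end{equation}
\end{para}

\begin{para}
Theorem~\ref{thm-horo} gives a uniform decomposition at every point of every normal
affine horospherical variety. This class contains the affine toric varieties and the
cones over flag varieties.

Theorem~\ref{thm-det} gives a uniform decomposition at the vertex of every generic,
symmetric or skew-symmetric determinantal variety, and of their exceptional analogues.
In this case the $n_i(p)$ are polynomials in $p$.
\end{para}

\begin{para}
Theorem~\ref{thm-limit} states that a uniform decomposition implies \eqref{eq-main},
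with an error of order $1/p$. The module $M$ is the direct sum of the $M_i$ in the
proportions $c_i$. One consequence is that the limit Hilbert--Kunz multiplicities of
all $\fm$-primary ideals of $R$ have a common denominator.
\end{para}

\begin{para}
The smallest example is the ring $R=\CC[x^2,xy,y^2]$ of symmetric $2\times2$ matrices
of rank at most one. Let $R'$ be the module of odd polynomials in $x,y$. For odd $p$,
\[
F_*R_k\simeq R_k^{\oplus(p^2+1)/2}\oplus {R'_k}^{\oplus(p^2-1)/2}\ .
\]
The larger Lie algebra is $\mathfrak{sp}_4$, and the two multiplicities are dimensions
of simple $\mathfrak{sp}_4$-modules. We may take $M=R\oplus R'$. It has rank two, three
generators and free rank one, so the limits for $I=\fm$ are $3/2$ and $1/2$.
\end{para}

\begin{para}
We do not settle the convergence problem for arbitrary singularities, or for invariant
rings of arbitrary representations of reductive groups. We do not give closed formulas
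for the limits. Also, \eqref{eq-uniform} concerns only the first Frobenius
pushforward, and we make no claim about finite $F$-representation type or about
rationality for a fixed prime.
\end{para}

\begin{para}
In \S\ref{sec-flag}, we recall the results of \cite{BMR,BM} and put them in the form
that we need. In \S\ref{sec-horo} and \S\ref{sec-det}, we construct the uniform
decompositions, by restricting to the zero section and to a conormal bundle,
respectively. In \S\ref{sec-limit}, we deduce \eqref{eq-main}.
\end{para}

\subsection*{Notations and conventions}

\begin{itemize}
\item
Any finite collection of finitely presented data over $\CC$ has a model over a finitely
generated subring $A\subset\CC$. A \emph{reduction} is a homomorphism $A\to k$ to an
algebraically closed field of characteristic $p>0$, and a subscript $k$ denotes base
change. A statement holds \emph{for all reductions} if it does so after enlarging $A$.
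In particular, $p$ may be assumed large. For each $A$, all but finitely many primes
occur.

\item
We use the usual consequences of generic freeness without comment. For all reductions,
base change commutes with kernels, images, $\Hom$ and cohomology of given coherent
sheaves on a scheme proper over an affine scheme. Non-zero modules stay non-zero,
finite lengths are preserved, and varieties stay integral of the same dimension.

\item
The schemes on which we use Frobenius are defined over $\QQ$, so their reductions are
defined over $\FF_p$. We write $F$ for the resulting $k$-linear Frobenius endomorphism.
It differs from the absolute Frobenius by an automorphism, so both give the same module
$F^e_*R_k$ up to isomorphism.

\item
For $q=p^e$, the ideal generated by $q$-th powers of elements of $I_k$ is $I_k^{[q]}$, and
\[
\eHK(I_k)=\lim_{e\to\infty}\frac{\ell(R_k/I_k^{[q]})}{q^d}\ ,\qquad
s(R_k)=\lim_{e\to\infty}\frac{\frk F^e_*\widehat R_k}{q^d}\ .
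\]

\item
We write $\add\cF$ for the class of direct summands of finite sums of copies of $\cF$.
The \emph{head} of a module of finite length is its largest semisimple quotient.
\end{itemize}

\section{The flag variety case}\label{sec-flag}

\subsection{The decomposition}

The result of this section, Theorem~\ref{thm-flag}, is essentially contained in
\cite{BMR,BM}. We need it for singular weights and for all alcoves, so we explain how
to derive it from the statements recalled in \S\ref{p-bmr}.

\begin{para}[The setting]\label{p-setting}
We fix the following notation.
\begin{itemize}
\item
$G$ is a split, simply connected semisimple group, with Lie algebra $\fg$, weight
lattice $\Lambda$, Weyl group $W$, and half sum of positive roots $\rho$.
\item
$B$ is the Borel subgroup given by the negative roots, $\cB=G/B$ has dimension $N$,
and $\cO(\lambda)$ is the line bundle on $\cB$ associated to the character $\lambda$ of $B$.
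\item
$T=\mathrm{T}^*\cB$ and $S=\Sym\fg$. The moment map embeds $T$ as a closed subscheme of
$\cB\times\Spec S$, and its fibre over the origin is the zero section $\cB$.
\item
A sheaf on $T$ is \emph{graded} if it is equivariant for scaling the fibres.
\item
An \emph{alcove} is a component of the complement in $\Lambda\otimes\mathbb{R}$ of the
hyperplanes $\langle x,\alpha^\vee\rangle=n$, for roots $\alpha$ and $n\in\ZZ$.
\end{itemize}
Given a reduction, let $\widehat S$ be the completion of $S_k$ at the origin, and put
$\widehat T=T_k\times_{\Spec S_k}\Spec\widehat S$. For a coherent sheaf $\cE$ on $T$,
let $\widehat\cE_k$ be the induced sheaf on $\widehat T$. Since $\widehat T$ is proper
over a complete local ring, its coherent sheaves form a Krull--Schmidt category, and
they are the same as coherent sheaves on the formal neighbourhood of the zero section.
\end{para}

\begin{para}[Differential operators]\label{p-bmr}
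Let $p$ be large, let $U$ be the enveloping algebra of $\fg_k$, and let $\cD^\lambda$ be
the sheaf of crystalline differential operators on $\cO(\lambda)$, for
$\lambda\in\Lambda$. We use the following results.
\begin{enumerate}
\item\label{i-az}
\cite[\S\S2.2--2.3, \S3.1 and Proposition~3.4.1]{BMR}.
The algebra $F_*\cD^\lambda$ is the pushforward of an Azumaya algebra of rank $p^{2N}$ on
$T_k$, so $\cD^\lambda$-modules can be viewed as sheaves on $T_k$. We have
$\mathrm{H}^{>0}(\cD^\lambda)=0$. The map $U\to\Gamma(\cD^\lambda)$ is surjective, and
sends $x^p-x^{[p]}$ to the function $x\in S_k$ for $x\in\fg_{\FF_p}$. The subalgebra $U^G$
maps to the scalars, and two weights $\lambda,\mu$ give the same character of $U^G$
exactly when $\mu+\rho\in W(\lambda+\rho)+p\Lambda$.

\item\label{i-split}
\cite[Theorem~5.1.1]{BMR}.
On $\widehat T$, the algebra $\cD^0$ is the endomorphism algebra of a vector bundle
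$\cM_0$. We twist $\cM_0$ by a line bundle from $\cB$ so that its restriction to the
zero section is the $\cD^0$-module $\cO$.
\end{enumerate}
Put $\cM_\lambda=\cO(\lambda)\otimes_{\cO_\cB}\cM_0$, using the action of
$\cO_\cB\subset\cD^0$ on each infinitesimal neighbourhood of the zero section. Then
$\cM_\lambda$ is a splitting bundle for $\cD^\lambda$ on $\widehat T$, and
\begin{equation}\label{eq-zero}
\cM_\lambda|_{\cB}\simeq F_*\cO(\lambda)\ ,\qquad
\cM_{\lambda+p\nu}\simeq\cM_\lambda\otimes_{\cO_{\widehat T}}\cO_{\widehat T}(\nu)\ .
\end{equation}
\begin{enumerate}[resume]
\item\label{i-equiv}
\cite[Theorems~3.2 and~5.4.1]{BMR}.
If $(\lambda+\rho)/p$ lies in an alcove, then $\mathrm{R}\Gamma(\cM_\lambda\otimes-)$ is an
equivalence between the bounded derived categories of coherent sheaves on $T_k$
set-theoretically supported on the zero section, and of finite-dimensional
$\End(\cM_\lambda)$-modules.

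\item\label{i-bm}
\cite[Theorems~1.5.1 and~1.6.7, Corollary~1.6.8]{BM}.
There is a graded vector bundle $\cE$ on $T$, defined over $\ZZ$ with finitely many
primes inverted, such that $\add\widehat\cE_k=\add\cM_0$ for all reductions.
\end{enumerate}
The bundle in \cite{BM} is defined on the Grothendieck--Springer resolution. The bundle
in \ref{i-bm} is its restriction to $T$, up to a dual and a twist that do not depend on $p$.
\end{para}

\begin{theorem}\label{thm-flag}
For each alcove $\Delta$, there are finitely many graded coherent sheaves $\cE_i$ on
$T_\CC$, and homogeneous polynomials $d_i$ on $(\Lambda\otimes\QQ)\times\QQ$ with rational
coefficients, such that the following holds for all reductions.

The sheaves $\widehat\cE_{i,k}$ are indecomposable and pairwise non-isomorphic, and
\begin{equation}\label{eq-flag}
\cM_\lambda\simeq\bigoplus_i\widehat\cE_{i,k}^{\,\oplus d_i(\lambda+\rho,\,p)}
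\end{equation}
for every $\lambda\in\Lambda$ such that $(\lambda+\rho)/p$ lies in the closure of $\Delta$.
\end{theorem}

\begin{example}
For $G=\mathrm{SL}_2$ and the fundamental alcove, restricting \eqref{eq-flag} to the zero
section gives $F_*\cO(b)\simeq\cO^{\oplus(b+1)}\oplus\cO(-1)^{\oplus(p-b-1)}$ on
$\mathbb{P}^1$, for $-1\leq b\leq p-1$.
\end{example}

\subsection{Proof of the decomposition}

\begin{lemma}\label{lem-indec}
Let $\cE$ be a graded coherent sheaf on $T_\CC$. Then $\cE$ is a direct sum of grading
shifts of graded sheaves $\cE_i$, such that the $\widehat\cE_{i,k}$ are indecomposable and
pairwise non-isomorphic for all reductions.
\end{lemma}

\begin{proof}
Morphisms between graded coherent sheaves form finitely generated graded $S$-modules, so
the spaces of morphisms of degree zero are finite-dimensional. Decompose $\cE$ into
graded indecomposables, and let the $\cE_i$ represent these up to shift.

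Let $S_+\subset S$ be the ideal of the origin. The algebra
$\End(\cE_i)/S_+\End(\cE_i)$ is finite-dimensional and graded, with local degree zero
part. It is therefore local: its radical is graded, and a $\ZZ$-grading of a product of
matrix algebras contains a complete set of primitive idempotents in degree zero. So it
is the sum of $\CC$ and a nilpotent ideal. This persists under reduction, and hence
$\End(\widehat\cE_{i,k})$ is local.

For $i\neq j$, every composite $\cE_i\to\cE_j\to\cE_i$ has zero image in the residue
field $\CC$. Otherwise some composite of homogeneous morphisms would be an automorphism,
and $\cE_i$ would be a summand of a shift of $\cE_j$. This vanishing also persists under
reduction and completion, so $\widehat\cE_{i,k}\not\simeq\widehat\cE_{j,k}$.
\end{proof}

\begin{lemma}\label{lem-translation}
Let $p$ be large. Suppose that $(\lambda+\rho)/p$ lies in an alcove $\Delta$, and that
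$(\mu+\rho)/p$ lies in its closure.
\begin{enumerate}
\item\label{i-onto}
We have $\cM_\mu\in\add\cM_\lambda$.
\item\label{i-cross}
Suppose that $(\mu+\rho)/p$ lies in the relative interior of a facet of $\Delta$, and let
$(\lambda'+\rho)/p$ be the reflection of $(\lambda+\rho)/p$ in that facet. If
$\lambda'>\lambda$, then there is an exact sequence
\begin{equation}\label{eq-cross}
0\to\cM_\lambda\to\cQ\to\cM_{\lambda'}\to0\ ,\qquad \cQ\in\add\cM_\mu\ .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual argument with translation functors; compare \cite[\S6]{BMR}. Let
$\xi,\eta$ be $\lambda,\mu$ in either order, and let $V$ be the simple $G_k$-module with
extremal weight $\eta-\xi$. The bundle $V\otimes\cO_\cB$ has an equivariant filtration
with quotients $\cO(\nu)$, for the weights $\nu$ of $V$, in which smaller weights come
first. It induces a filtration of $V\otimes_k\cM_\xi$ with quotients $\cM_{\xi+\nu}$,
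stable under $\cO_\cB$ and under the diagonal action of $\fg_k$.

The element $x^p-x^{[p]}$ is primitive and kills $V$, so it acts through the second
factor. Since $\cO_T$ is generated by functions on $\cB$ and by $S$, the filtration
consists of coherent subsheaves on $\widehat T$, and $U$ acts by endomorphisms of these
sheaves. Take the generalized eigenspace of $U^G$ for the character given by $\eta$. It
is a summand of $V\otimes_k\cM_\xi$, filtered by those $\cM_{\xi+\nu}$ for which
$\xi+\nu+\rho\in W(\eta+\rho)+p\Lambda$.

Here $\Lambda$ may be replaced by the root lattice, because $\xi+\nu$ is congruent to
$\eta$ modulo the root lattice, whose index is prime to $p$. By \cite[II.7.7]{Jan}, the
points $(\xi+\nu+\rho)/p$ that occur form the orbit of $(\eta+\rho)/p$ under the
stabilizer of $(\xi+\rho)/p$ in the affine Weyl group, and each occurs once. The choice
$(\xi,\eta)=(\lambda,\mu)$ gives \ref{i-onto}, and the other choice gives \ref{i-cross}.
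\end{proof}

\begin{para}[Multiplicities]\label{p-mult}
Call an alcove $\Delta$ \emph{good} if there is a graded coherent sheaf $\cE$ on $T_\CC$
such that, for all reductions, $\add\widehat\cE_k=\add\cM_\lambda$ whenever
$(\lambda+\rho)/p\in\Delta$. Such $\lambda$ exist for large $p$, and by
Lemma~\ref{lem-translation}\,\ref{i-onto} it is enough to check one of them. We show
that the theorem holds for good alcoves.

Take the $\cE_i$ from Lemma~\ref{lem-indec}. The polynomials
$h_i(\nu)=\chi(\cB,\cE_i|_\cB\otimes\cO(\nu))$ have rational coefficients and are unchanged
by reduction. They are linearly independent. Indeed, applying \S\ref{p-bmr}\,\ref{i-equiv}
to the simple modules gives complexes $\mathcal S_j$, supported on the zero section, with
$\chi(\widehat\cE_{i,k}\otimes\mathcal S_j)=\delta_{ij}$. By d\'evissage, the class of
$\mathcal S_j$ comes from the Grothendieck group of $\cB_k$, which is generated by the
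$\cO(\nu)$. So a relation $\sum a_ih_i=0$ forces $a_j=0$ for all $j$.

Now let $(\lambda+\rho)/p$ lie in the closure of $\Delta$. By
Lemma~\ref{lem-translation}\,\ref{i-onto}, the bundle $\cM_\lambda$ is a sum of the
$\widehat\cE_{i,k}$, with some multiplicities $m_i$. By \eqref{eq-zero}, the projection
formula and Weyl's dimension formula,
\[
\sum_i m_i\,h_i(\nu)=\chi\bigl(\cO(\lambda+p\nu)\bigr)
=\prod_{\alpha>0}\frac{\langle\lambda+\rho+p\nu,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}\ .
\]
Fix $\QQ$-linear functionals on polynomials in $\nu$ that are dual to the $h_i$. Applying
them expresses $m_i$ as a fixed homogeneous polynomial of degree $N$ in $(\lambda+\rho,p)$.
\end{para}

\begin{para}[Crossing a wall]\label{p-wall}
Let $\Delta$ be good, and let $\Delta'$ be adjacent to it across a hyperplane
$\langle x,\alpha^\vee\rangle=n$, where $\alpha>0$ and $\Delta'$ lies on the side where
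$\alpha^\vee$ is larger. We show that $\Delta'$ is good.

Let $\cE=\bigoplus_i\cE_i$ be the sum of the sheaves for $\Delta$. Let $\cG$ be the sum
of those $\cE_i$ for which $d_i(-,1)$ is not identically zero on the hyperplane. For large
$p$, the relative interior of $p$ times the common facet contains large grids of points
of $\Lambda$, while the $d_i$ have bounded degree. So we may choose $\mu+\rho$ in it
such that $\add\cM_\mu=\add\widehat\cG_k$.

Recall that a morphism $\cF\to\cQ$ with $\cQ\in\add\cM_\mu$ is a \emph{left
approximation} if every morphism $\cF\to\cM_\mu$ factors through it. The first morphism
in \eqref{eq-cross} is one. Indeed, $\cM_\mu\in\add\cM_{\lambda'}$, and
$\Ext^1(\cM_{\lambda'},\cM_{\lambda'})=0$ by \S\ref{p-bmr}\,\ref{i-az}, so
$\Ext^1(\cM_{\lambda'},\cM_\mu)=0$.

Over $\CC$, choose homogeneous generators of the $S$-module $\Hom(\cE,\cG)$. They define a
graded morphism $u$ from $\cE$ to a finite sum of shifts of $\cG$, and $\widehat u_k$ is a
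left approximation for all reductions. In a Krull--Schmidt category, every left
approximation is the sum of a minimal one and a morphism $0\to\cQ'$. The minimal one is
unique up to isomorphism, and additive in $\cF$. Since
$\add\widehat\cE_k=\add\cM_\lambda$, comparing cokernels gives
\[
\add\bigl(\coker\widehat u_k\oplus\widehat\cG_k\bigr)
=\add(\cM_{\lambda'}\oplus\cM_\mu)=\add\cM_{\lambda'}\ .
\]
The sheaf $\coker u\oplus\cG$ therefore shows that $\Delta'$ is good.
\end{para}

\begin{para}[Proof of Theorem~\ref{thm-flag}]
The fundamental alcove is good by \S\ref{p-bmr}\,\ref{i-bm}. A minimal gallery from it to
any alcove in the dominant chamber crosses every wall in the direction considered in
\S\ref{p-wall}, so those alcoves are good. Every alcove is a $\Lambda$-translate of one of
them, and translation preserves goodness by \eqref{eq-zero}. Now apply \S\ref{p-mult}. \qed
\end{para}

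\section{The horospherical case}\label{sec-horo}

\subsection{The decomposition}

\begin{para}[The setting]\label{p-horo}
Let $\sigma\subset\mathbb{R}^n$ be a rational polyhedral cone with non-empty interior,
where $n\geq1$. Let $\pi\colon\ZZ^n\to\Lambda$ be a homomorphism sending
$\sigma\cap\ZZ^n$ to dominant weights, and put
\begin{equation}\label{eq-horo}
R=\bigoplus_{m\in\sigma\cap\ZZ^n}\mathrm{H}^0\bigl(\cB,\cO(\pi m)\bigr)\ .
\end{equation}
These are the coordinate rings of the normal affine horospherical varieties \cite{VP}.

The same formula over $\ZZ$ gives a finitely generated model whose formation commutes
with base change. This follows from Gordan's lemma, Kempf's vanishing theorem, and the
surjectivity of multiplication of sections of dominant line bundles
\cite[II.4.5 and II.14.20]{Jan}.
\end{para}

\begin{theorem}\label{thm-horo}
Let $R$ be as in \S\ref{p-horo}, and let $\fm\subset R$ be any maximal ideal. Then
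$(R,\fm)$ has a uniform decomposition.
\end{theorem}

\noindent
The proof, in \S\ref{ss-horo}, gives \eqref{eq-uniform} even before completion.

\subsection{Examples}

\begin{example}[Cones over flag varieties]
For $n=1$ and $\sigma=\mathbb{R}_{\geq0}$, we obtain the section rings of ample line bundles
on the varieties $G/P$. A fundamental weight of a special linear group gives the
Pl\"ucker ring of a Grassmannian. The highest root of a simple group gives the closure
of the minimal nilpotent orbit.
\end{example}

\begin{example}[Toric rings and Cox rings]
For $\pi=0$, we obtain the normal affine toric rings, and the proof below becomes the
decomposition into conic modules in \cite{Bru}. For $\pi$ an isomorphism and $\sigma$ the
dominant cone, we obtain the Cox ring of $\cB$.
\end{example}

\subsection{Proof of the decomposition}\label{ss-horo}

\begin{para}[The summands]
Write $\sigma=\{x\mid l_j(x)\geq0\text{ for all }j\}$, with non-zero integral linear forms
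$l_j$. For $x\in[0,1]^n$, put $\Sigma(x)=\{m\in\ZZ^n\mid x+m\in\sigma\}$. This set depends
only on the integers $\lfloor l_j(x)\rfloor$, so it takes finitely many values. Each is a
finite union of translates of $\sigma\cap\ZZ^n$.

For such a set $\Sigma$ and a coherent sheaf $\cE$ on $T$, define the $R$-module
\[
M(\Sigma,\cE)=\bigoplus_{m\in\Sigma}\mathrm{H}^0\bigl(\cB,\cE|_\cB\otimes\cO(\pi m)\bigr)\ .
\]
It is the module of sections of a coherent sheaf on the relative spectrum of
$\bigoplus_{m\in\sigma\cap\ZZ^n}\cO(\pi m)$. This scheme is closed in $\cB\times\Spec R$,
since dominant line bundles are globally generated. So $M(\Sigma,\cE)$ is finitely
generated, and its formation commutes with reduction.

Group the degrees in \eqref{eq-horo} by their residues $u\in\{0,\dots,p-1\}^n$ modulo $p$.
The projection formula gives an isomorphism of $R_k$-modules
\[
F_*R_k\simeq\bigoplus_u\ \bigoplus_{m\in\Sigma(u/p)}
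\mathrm{H}^0\bigl(\cB_k,F_*\cO(\pi u)\otimes\cO(\pi m)\bigr)\ .
\]
For each pair $(u,p)$, choose an alcove $\Delta$ whose closure contains $(\pi u+\rho)/p$.
These points lie in a bounded set, so only finitely many alcoves are used. Write
$\cE^\Delta_i$ and $d^\Delta_i$ for the data in Theorem~\ref{thm-flag}. Restricting
\eqref{eq-flag} to the zero section, we obtain
\begin{equation}\label{eq-horo-dec}
F_*R_k\simeq\bigoplus_u\bigoplus_i
M\bigl(\Sigma(u/p),\cE_i^\Delta\bigr)_k^{\oplus d_i^\Delta(\pi u+\rho,\,p)}\ .
\end{equation}
Only finitely many triples $(\Sigma,\Delta,i)$ appear as $p$ varies. We discard those
whose module is zero, and estimate the total multiplicity of each of the others.
\end{para}

\begin{para}[A bound]
Let $P\supset B$ be the parabolic subgroup whose Levi roots are the roots orthogonal to
$\pi(\ZZ^n)$, and put $N_P=\dim G/P$. The bundles $\cO(\pi m)$ descend along
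$f\colon\cB\to G/P$, and are very ample there for $m$ in the interior of $\sigma$. Hence
$d=n+N_P$.

If $M(\Sigma,\cE_i^\Delta)\neq0$, then $f_*(\cE^\Delta_{i,k}|_\cB)\neq0$. The vector bundle
$f_*F_*\cO(\pi u)=F_*\cO_{G/P}(\pi u)$ has rank $p^{N_P}$, and contains this sheaf as a
summand at least $d_i^\Delta(\pi u+\rho,p)$ times. So every remaining exponent in
\eqref{eq-horo-dec} satisfies
\begin{equation}\label{eq-bound}
0\leq d_i^\Delta(\pi u+\rho,p)\leq p^{N_P}\ .
\end{equation}
\end{para}

\begin{para}[Proof of Theorem~\ref{thm-horo}]
Cut $[0,1]^n$ into finitely many full-dimensional rational polytopes $\Pi$, along the
hyperplanes $l_j(x)\in\ZZ$ and $\langle\pi x,\alpha^\vee\rangle\in\ZZ$, where $\alpha$ is
not a Levi root. For positive Levi roots and large $p$, we have
$0<\langle\pi u+\rho,\alpha^\vee\rangle<p$. So there is a constant $C$ with the following
property: if $u/p\in\Pi$ is at distance at least $C/p$ from the boundary of $\Pi$, then
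$\Sigma(u/p)$ and $\Delta$ depend only on $\Pi$. There are $O(p^{n-1})$ other residues
$u$, and by \eqref{eq-bound} they contribute $O(p^{d-1})$ to each multiplicity.

Fix $\Pi$ and a remaining triple $(\Sigma,\Delta,i)$ belonging to it. The polynomial
$(u,t)\mapsto d_i^\Delta(\pi u+\rho,t)$ has total degree at most $N_P$. Otherwise, since
the points $u/p$ become dense in $\Pi$, the bound \eqref{eq-bound} would force its top
homogeneous part to vanish on $\Pi\times\{1\}$, hence identically. Let $g$ be its part of
degree $N_P$. Comparing a Riemann sum with an integral, the contribution of $\Pi$ is
\[
p^d\int_\Pi g(x,1)\,\mathrm{d}x+O(p^{d-1})\ .
\]
The integral of a rational polynomial over a rational polytope is rational. Summing over
$\Pi$ shows that \eqref{eq-horo-dec} is a uniform decomposition. \qed
\end{para}

\section{The determinantal case}\label{sec-det}

\subsection{The decomposition}

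\begin{para}[The setting]\label{p-det}
Keep the notation of \S\ref{p-setting}. Let $P\supset B$ be a maximal parabolic subgroup,
with Lie algebra $\fp$, and let $\omega$ generate its character group. Assume that the
nilradical $\fu$ of the opposite parabolic subalgebra is abelian. For a scalar $t$, the
generalized Verma module
\[
V(t)=U(\fg)\otimes_{U(\fp)}\CC_{t\omega}
\]
is identified with $\Sym\fu$, on which $\fu$ acts by multiplication.

We call $R=\Sym\fu/J$ a \emph{Wallach ring} if $J$ is a prime ideal, defined over $\QQ$,
which is a $\fg$-submodule of $V(t)$ for some $t\in\frac12\ZZ$. Such an ideal is stable
under the centre of the Levi subalgebra, so it is homogeneous. We let $\fm$ be the
homogeneous maximal ideal of $R$.
\end{para}

\begin{theorem}\label{thm-det}
Every Wallach ring $(R,\fm)$ has a uniform decomposition in which the multiplicities
$n_i(p)$ are polynomials in $p$ with rational coefficients.
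\end{theorem}

\noindent
The proof is in \S\ref{ss-det}.

\subsection{Examples}

\begin{example}[Classical determinantal rings]\label{eg-classical}
Consider the following actions of a group $H$ on a vector space $X$, where $r$ is even
and $n\geq 3$ in the last row.
\[
\begin{array}{c|c|c|c|c}
H & X & \fu^* & \fg & |t|\\ \hline
\mathrm{GL}_r & \mathrm{Mat}_{m\times r}\oplus\mathrm{Mat}_{r\times n}
 & \mathrm{Mat}_{m\times n} & \mathfrak{sl}_{m+n} & r\\
\mathrm{O}_r & \mathrm{Mat}_{r\times n} & \Sym^2\CC^n & \mathfrak{sp}_{2n} & r/2\\
\mathrm{Sp}_r & \mathrm{Mat}_{r\times n} & \bigwedge^2\CC^n & \mathfrak{so}_{2n} & r
\end{array}
\]
By the fundamental theorems of invariant theory, $\CC[X]^H$ is generated by the quadratic
invariants, and is the ring of functions on the matrices of rank at most $r$ in $\fu^*$.
Multiplication by these invariants and the invariant second order operators with
constant coefficients generate an action of $\fg$, in which $\fu$ acts by the former
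\cite{How}. The function $1$ is an eigenvector for $\fp$ of weight $t\omega$. Thus
$\CC[X]^H$ is a quotient of $V(t)$, and the first three rings in \S\ref{p-list} are Wallach
rings.
\end{example}

\begin{example}[Other Levi orbits]
More generally, the coordinate ring of the closure of any orbit of the Levi subgroup in
$\fu^*$ is a Wallach ring \cite{Jos,EH}. For $G$ of type $\mathrm{E}_7$, this includes the
Cartan cubic hypersurface in $\CC^{27}$.
\end{example}

\subsection{Proof of the decomposition}\label{ss-det}

Let $f\colon\cB\to G/P$ be the projection, $y$ the base point, and $Z=f^{-1}(y)=P/B$. The
conormal bundle of $Z$ is a closed subscheme $T_Z\simeq\fu^*\times Z$ of $T$, on which the
moment map is the projection to $\fu^*=\fp^\perp$. We regard $\Sym\fu$ and $R$ as
$S$-algebras through $\fg\to\fg/\fp=\fu$. Put $a=\dim\fu$.

\begin{para}[The Verma module as a $\cD$-module]\label{p-delta}
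Fix a reduction, and let $\lambda=b\omega$ with $b\in\ZZ$. The big cell around $y$ is the
vector group $\mathbb{A}^a$ with Lie algebra $\fu_k$. Its action identifies the preimage of
the cell with $\mathbb{A}^a\times Z$, and trivializes $\cO(\lambda)$ there.

Let $\delta$ be the quotient of the sheaf of crystalline differential operators on
$\cO_{G/P}(\lambda)$ by the left ideal generated by the functions vanishing at $y$. In
the chart, $\delta=k[\partial_1,\dots,\partial_a]$, and $\fu_k$ acts by the constant vector
fields. The vector fields from $\fp_k$ vanish at $y$, so $\fp_k$ acts on $1\in\delta$ by a
character. This character is the sum of $\lambda$ and a divergence term $b_0\omega$,
where the integer $b_0$ depends only on $P$.

Put $\varepsilon=0$ if $t\in\ZZ$, and $\varepsilon=1/2$ otherwise. From now on we take
\begin{equation}\label{eq-lambda}
\lambda=(t-b_0+\varepsilon p)\,\omega\in\Lambda\ .
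\end{equation}
Then $\delta\simeq V(t)_k$ as $U$-modules, and $J_k\subset\delta$ is a submodule.

The pullback $\cP=f^*\delta$ is a $\cD^\lambda$-module with $\Gamma(\cP)=\delta$. In the
chart it is $\delta\boxtimes\cO_Z$. The $p$-th powers of the coordinates kill $\delta$,
which is free of rank $p^a$ over $k[\partial_1^p,\dots,\partial_a^p]$, and $\cO_Z$ has
zero $p$-curvature. Therefore, as a sheaf on $T_k$, the module $\cP$ is a vector bundle of
rank $p^N$ on $T_{Z,k}$. A root vector $x\in\fu$ has $x^{[p]}=0$, so as modules over $S_k$,
\begin{equation}\label{eq-frob}
\delta=F_*\Sym\fu_k\ ,\qquad \delta/J_k=F_*R_k\ .
\end{equation}

Put $\widehat\delta=\delta\otimes_{S_k}\widehat S$ and $E=\End(\cM_\lambda)$. By
\S\ref{p-bmr}\,\ref{i-az} and \ref{i-split}, the algebra
$E=\Gamma(\cD^\lambda)\otimes_{S_k}\widehat S$ is a quotient of $U\otimes_{S_k}\widehat S$.
It acts on $\widehat\delta$, and $F_*\widehat R_k$ is a quotient $E$-module.
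\end{para}

\begin{lemma}\label{lem-verma}
Let $\widehat T_Z\subset\widehat T$ be the base change of $T_{Z,k}$. There is an isomorphism
of $E$-modules
$\widehat\delta\simeq\Gamma(\widehat T_Z,\cM_\lambda|_{\widehat T_Z})$.
\end{lemma}

\begin{proof}
On $\widehat T_Z$, both $\cP$ and $\cM_\lambda$ are locally free of rank $p^N$ and are
modules over the same Azumaya algebra of rank $p^{2N}$. So they differ by tensoring with
a line bundle $\mathcal L$.

By \eqref{eq-zero} and the product description in \S\ref{p-delta}, each of them restricts
on $\{0\}\times Z$ to $(F_*\cO_Z)^{\oplus p^a}$. Taking determinants shows that
$\mathcal L|_Z$ is torsion, hence trivial, as $Z$ is a flag variety. Since
$\mathrm{H}^1(Z,\cO_Z)=0$, a trivialization extends to all infinitesimal neighbourhoods of
$Z$ in $\fu^*\times Z$. Thus $\mathcal L$ is trivial, and we take global sections.
\end{proof}

The ring $\widehat R_k$ is a domain, since its associated graded ring is $R_k$. Let $K$
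be its field of fractions, regarded as an $\widehat S$-algebra.

\begin{lemma}\label{lem-head}
The $E$-module $F_*\widehat R_k$ is the image of $\widehat\delta$ in the head of the
$(E\otimes_{\widehat S}K)$-module $\widehat\delta\otimes_{\widehat S}K$.
\end{lemma}

\begin{proof}
By \eqref{eq-frob}, $\widehat\delta\otimes_{\widehat S}K$ is a finite-dimensional
commutative $K$-algebra generated by $\fu$. The ideal generated by $J_k$ is nilpotent,
because $F(J_k)$ maps to zero. The quotient by this ideal is
$F_*\widehat R_k\otimes_{\widehat R_k}K=F_*K$, which is a field. So the algebra is local,
and $J_k$ generates its maximal ideal.

This ideal is an $(E\otimes K)$-submodule. Conversely, every submodule is an ideal, since
$\fu$ acts by multiplication. Hence there is a unique maximal submodule, and the head is
$F_*K$. The lemma follows because $F_*\widehat R_k\to F_*K$ is injective.
\end{proof}

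\begin{para}[The modules in characteristic zero]\label{p-char0}
By \eqref{eq-lambda}, the points $(\lambda+\rho)/p$ converge along a fixed ray as
$p\to\infty$. So they lie in the closure of a single alcove for all large $p$. Let $\cE_i$
and $d_i$ be the data of Theorem~\ref{thm-flag} for this alcove. Then
\[
n_i(p)=d_i(\lambda+\rho,p)
\]
is a polynomial in $p$ with rational coefficients. Discard the indices for which it is
the zero polynomial, so that $n_i(p)>0$ for large $p$. Over $\CC$, put
\[
\cE=\bigoplus_i\cE_i\ ,\qquad E'=\End(\cE)\ ,\qquad V'=\Gamma(T_Z,\cE|_{T_Z})\ .
\]
Thus $E'$ is a finite $S$-algebra, and $V'$ is a finitely generated $E'$-module.

Let $K_0$ be the field of fractions of $R$, and let $Q$ be the image of $V'$ in the head
of the $(E'\otimes_SK_0)$-module $V'\otimes_SK_0$. It is a finitely generated,
torsion-free $R$-module. We define $M_i=e_iQ$, where $e_i\in E'$ is the projector onto
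$\cE_i$.
\end{para}

\begin{lemma}\label{lem-spread}
For all reductions, $\widehat Q_k$ is the image of
$\widehat V'_k=V'_k\otimes_{S_k}\widehat S$ in the head of the
$(E'_k\otimes_{S_k}K)$-module $V'_k\otimes_{S_k}K$.
\end{lemma}

\begin{proof}
The quotient of $E'\otimes_SK_0$ by its radical is a separable algebra, since $K_0$ has
characteristic zero. Clearing denominators, we find $0\neq c\in R$ and a nilpotent ideal
$\mathfrak r\subset E'\otimes_SR[1/c]$, such that the quotient algebra has a separability
idempotent over $R[1/c]$, and
\[
Q[1/c]=(V'\otimes_SR[1/c])\big/\mathfrak r\,(V'\otimes_SR[1/c])\ .
\]
For all reductions, these properties persist and $c_k\neq0$. After base change to $K$,
the image of $\mathfrak r$ is a nilpotent ideal with semisimple quotient, so it is the
radical. Therefore $Q_k\otimes K$ is the head of $V'_k\otimes K$.

The module $Q$ embeds in a finite free $R$-module, and this embedding stays injective
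after reduction and completion. So $\widehat Q_k\to Q_k\otimes K$ is injective. As
$\widehat V'_k\to\widehat Q_k$ is surjective, the lemma follows.
\end{proof}

\begin{para}[Proof of Theorem~\ref{thm-det}]
Fix an isomorphism \eqref{eq-flag}, and let $e\in E$ be the projector onto one copy of each
$\widehat\cE_{i,k}$. Then $EeE=E$ and $eEe=E'_k\otimes_{S_k}\widehat S$. So $L\mapsto eL$ is
an $\widehat S$-linear equivalence between the module categories, also after base change
to $K$, and in particular it preserves heads and images. Moreover, every $E$-module $L$ is
isomorphic over $\widehat S$ to $\bigoplus_i(e_i\,eL)^{\oplus n_i(p)}$.

Lemma~\ref{lem-verma} gives $e\widehat\delta\simeq\widehat V'_k$. By
Lemmas~\ref{lem-head} and~\ref{lem-spread}, it follows that
$eF_*\widehat R_k\simeq\widehat Q_k$. Hence
\[
F_*\widehat R_k\simeq\bigoplus_i\widehat M_{i,k}^{\,\oplus n_i(p)}
\]
as $\widehat S$-modules, and so as $\widehat R_k$-modules. Discard the $M_i$ that are zero.
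The others have positive rank, while $F_*\widehat R_k$ has rank $p^d$. Thus
$n_i(p)\leq p^d$ for all large primes, and the polynomials $n_i$ have degree at most $d$. \qed
\end{para}

\section{Passing to the limit}\label{sec-limit}

\subsection{The limit formulas}

\begin{theorem}\label{thm-limit}
Suppose that $(R,\fm)$ has a uniform decomposition, in the notation of \S\ref{p-uniform}.
Choose a positive integer $D$ such that all $Dc_i$ are integers, and put
$M=\bigoplus_iM_i^{\oplus Dc_i}$. Then $\rk M=D$, and for every $\fm$-primary ideal
$I\subset R$ there is a constant $C$ such that, for all reductions,
\[
\Bigl|\,\eHK(I_k)-\frac{\ell(M/IM)}{\rk M}\,\Bigr|\leq\frac Cp\ ,
\qquad
\Bigl|\,s(R_k)-\frac{\frk M}{\rk M}\,\Bigr|\leq\frac Cp\ .
\]
In particular, these estimates hold at every point of a normal affine horospherical
variety, and for every Wallach ring of positive dimension, hence for all the rings listed
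in \S\ref{p-list}.
\end{theorem}

\noindent
If $I$ and $\fm$ are defined over $\QQ$, then the invariants can be computed over $\FF_p$,
and the theorem says that they converge as $p$ runs through all primes.

\subsection{Proof of the limit formulas}

The comparison between successive powers of Frobenius follows the method of
\cite{Tuc,PT}; see \cite{Smi} for Hilbert--Kunz multiplicities in families. We give the
argument in order to see that the constants do not depend on the reduction.

\begin{para}[The first Frobenius power]
Taking ranks in \eqref{eq-uniform} gives $\sum_in_i(p)\rk M_i=p^d$. So
$\sum_ic_i\rk M_i=1$, and $\rk M=D$.

The free rank of a module $L$ is the rank of the pairing $\Hom(L,R)\times L\to R/\fm$. It
is therefore additive and unchanged by completion, and for the $M_i$ it is unchanged by
reduction. The same holds for $\ell(L/IL)$. So \eqref{eq-uniform} gives
\begin{equation}\label{eq-first}
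\ell(R_k/I_k^{[p]})=\sum_in_i(p)\,\ell(M_i/IM_i)\ ,\qquad
\frk F_*\widehat R_k=\sum_in_i(p)\frk M_i\ .
\end{equation}
After division by $p^d$, these differ from the asserted limits by $O(1/p)$. For Wallach
rings, both numbers in \eqref{eq-first} are polynomials in $p$.
\end{para}

\begin{para}[A uniform bound]
Over $\CC$, choose morphisms in both directions between $M_i$ and $R^{\oplus\rk M_i}$ that
are generically isomorphisms, and choose $0\neq c\in R$ killing all their cokernels.
Reducing and summing them gives morphisms
\[
\phi\colon\widehat R_k^{\oplus p^d}\to F_*\widehat R_k\ ,\qquad
\psi\colon F_*\widehat R_k\to\widehat R_k^{\oplus p^d}\ ,
\]
whose cokernels are killed by $c$ and generated by at most $C_1p^d$ elements. Here and
below, constants are independent of the reduction and of $q=p^e$.

If $I$ has $g$ generators and contains $\fm^v$, then
$\fm_k^{gvq}\subset I_k^{[q]}\subset\fm_k^{[q]}$. By generic freeness for the associated
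graded ring of $R/(c)$ at $\fm$, the lengths of $R_k/((c)+\fm_k^j)$ agree with those in
characteristic zero for all $j$ at once. They are at most $C_2\,j^{d-1}$ for $j\geq1$. So
if $L$ is the cokernel of $\phi$ or of $\psi$, then
\begin{equation}\label{eq-error}
\ell(L/\fm_k^{[q]}L)\leq\ell(L/I_k^{[q]}L)\leq C_3\,p^dq^{d-1}\ .
\end{equation}
\end{para}

\begin{para}[Proof of Theorem~\ref{thm-limit}]
Put $h_e=\ell(R_k/I_k^{[q]})$ and $a_e=\frk F^e_*\widehat R_k$. Reducing $\phi$ and $\psi$
modulo $I_k^{[q]}$ and using \eqref{eq-error} gives
\[
|h_{e+1}-p^dh_e|\leq C_3\,p^dq^{d-1}\ .
\]

For free ranks, suppose that a morphism $L'\to L''$ has a cokernel with $w$ generators.
Then $\frk L'\geq\frk L''-w$. Indeed, compose it with a surjection from $L''$ to a free
module of rank $\frk L''$. The composite has rank at least $\frk L''-w$ modulo the maximal
ideal, so $L'$ surjects onto a free module of that rank. Apply this to $F^e_*\phi$ and
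$F^e_*\psi$. The minimal number of generators of $F^e_*L$ is $\ell(L/\fm_k^{[q]}L)$, so
\[
|a_{e+1}-p^da_e|\leq C_3\,p^dq^{d-1}\ .
\]

Divide both inequalities by $p^{(e+1)d}$ and sum over $e\geq1$. We obtain
\[
\Bigl|\,\eHK(I_k)-\frac{h_1}{p^d}\,\Bigr|\leq\frac{C_3}{p-1}\ ,\qquad
\Bigl|\,s(R_k)-\frac{a_1}{p^d}\,\Bigr|\leq\frac{C_3}{p-1}\ .
\]
Together with \eqref{eq-first}, this proves the estimates. The last assertion follows
from Theorems~\ref{thm-horo} and~\ref{thm-det} and Example~\ref{eg-classical}. \qed
\end{para}

\end{document}
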